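# LORENZ MAPS OF BOUNDED TYPE HAVE NO WANDERING INTERVALS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinitely renormalizable $\mathcal C^2$ Lorenz map of bounded combinatorial type has no wandering intervals, whatever its critical exponent $\rho>1$. No a priori bounds are assumed, and the renormalizations may degenerate. It follows that the critical orbits are dense in a minimal Cantor set. If all periodic orbits are repelling, this set attracts almost every point and the combinatorial type determines the map up to topological conjugacy.

## 1. Introduction

Renormalization theory in one dimension starts from the fact that combinatorics determines topology. For unimodal maps and critical circle maps this holds because there are no wandering intervals (see [12]). The proofs use either the symmetry of a turning point or the invertibility of the map. A Lorenz map has neither property, and the two sides of its critical point can live on unrelated scales.

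Martens and de Melo [7, Conjecture 1.14] conjectured that a $\mathcal C^2$ Lorenz map with exponent $\rho>1$ has a wandering interval only if it has a Cherry attractor. In particular, an infinitely renormalizable map should have none. Winckler [13] found a hyperbolic renormalization fixed point and described the Cantor attractor of the maps on its stable manifold. He later conjectured [14] that for every stationary type the critical orbits generate a minimal Cantor attractor, and that the maps of that type form one topological class.

These statements are known for certain monotone types and maps with negative Schwarzian derivative, by work of Martens and Winckler [9, 11]; see also Gaidashev [3]. The known proofs bound the distortion of the first-entry maps, under restrictions on the return times. For general types such bounds are not available. Moreover, the renormalizations need not stay in a compact set, even for stationary types [11]. Related results are those of Berry and Mestel [1] on Lorenz maps with bounded nonlinearity, and of Kozlovski and van Strien [6] on period doubling for strongly asymmetric unimodal maps. Brandão, Palis and Pinheiro [2] study attractors without excluding wandering intervals.

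The main result of this paper is that there are no wandering intervals for any bounded type and any exponent $\rho>1$, in the $\mathcal C^2$ category. We do not bound the distortion of the renormalizations. We show instead that a wandering interval would approach the critical point more slowly than its own growth allows.

Section 2 states the main theorem and Section 3 derives its consequences. Section 4 outlines the proof, which occupies Sections 5–8.

## 2. Statement of the main result

**Definition 2.1.** Let $I$ be a compact interval with $0$ in its interior. A *Lorenz map* with *critical exponent* $\rho>1$ is a map $f:I\setminus\{0\}\to I$ of the form
$$f(x)=\varphi_-(-|x|^\rho)\quad(x<0),\qquad f(x)=\varphi_+(x^\rho)\quad(x>0),$$
where $\varphi_\pm$ are increasing $\mathcal C^2$ diffeomorphisms between compact intervals. The *critical orbits* are the orbits of $f(0^-)$ and $f(0^+)$.

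**Definition 2.2.** An interval $C=(-l,r)\ni0$ is a *return interval* if the first-return map to $C$ has a single branch $A$ on $C^-=(-l,0)$ and a single branch $B$ on $C^+=(0,r)$, with $A(-l)=-l$ and $B(r)=r$.

The map $f$ is *infinitely renormalizable* if there are return intervals $C_0\supset C_1\supset\cdots$, with first-return maps $f_n=(A_n,B_n)$, such that both return times of $C_{n+1}^\pm$ under $f_n$ are at least $2$. It is of *bounded type* if these times are also at most some $N$ independent of $n$. The itineraries of $C_{n+1}^\pm$ under $f_n$ form the *combinatorial type*.

*Remark* 2.3. Return intervals are bounded by periodic points, as in [7, 9]. This excludes Cherry maps, which do have wandering intervals.

**Definition 2.4.** An open interval $J$ is *wandering* if every iterate of $f$ is continuous on $J$, the images $f^t(J)$ are pairwise disjoint, and they do not converge to a periodic orbit.

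**Theorem 2.5** (Main Theorem). *An infinitely renormalizable Lorenz map of bounded type has no wandering intervals.*

*Remark* 2.6. No assumption is made on the Schwarzian derivative, on periodic attractors, or on the ratio of the two sides of $C_n$. The bound $N$ is used in an essential way, and we make no claim about unbounded types. We also do not prove that the Cantor set below has measure zero, or that the topological classes are manifolds.

## 3. Consequences of the main result

Let $f$ be infinitely renormalizable of bounded type, and let $\Lambda$ be the closure of its critical orbits. We use the elementary facts collected in Sections 5.1 and 5.4. The *floors* of level $n$ are the images of $C_n^\pm$ before their return to $C_n$.

**Theorem 3.1** (Cantor attractor). *The set $\Lambda$ is a Cantor set. Every infinite orbit which enters all the $C_n$ has $\omega$-limit set $\Lambda$. This includes both critical orbits and every orbit in $\Lambda$ that avoids $0$. All these orbits equidistribute with respect to one probability measure. If all periodic orbits of $f$ are hyperbolic and repelling, then Lebesgue almost every orbit is of this kind.*

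*Proof.* The maximal length of a floor of level $n$ tends to zero. Otherwise some interval would lie in floors of infinitely many levels, and it would be wandering by Lemma 5.4.

Let $\Lambda_n$ be the closure of the union of $C_n$ and its floors. These sets decrease and contain the critical orbits. Each floor has an endpoint on a critical orbit, so $\Lambda=\bigcap\Lambda_n$. An orbit which enters $C_n$ stays in $\Lambda_n$ and visits both halves of $C_n$ infinitely often, hence every floor. This gives the claim on $\omega$-limit sets. Every orbit in $\Lambda\subset\Lambda_{n+1}$ enters $C_n$.

The critical orbits are infinite and recurrent, so $\Lambda$ is perfect. If $\Lambda$ contained an interval, an iterate of that interval would contain $0$, by Lemma 5.4 and Theorem 2.5. Then $\Lambda$ would contain an endpoint of some $C_n$, whose orbit never enters $C_n$. Thus $\Lambda$ is a Cantor set.

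The visits of $C_{n+1}^\pm$ to $C_n^\pm$ are counted by a $2\times2$ matrix with entries in $[1,N]$. Products of such matrices contract the positive cone to a ray. So the frequencies of visits to $C_n^\pm$ exist and are the same for all the orbits considered. Since the floors shrink, equidistribution follows.

Finally, suppose all periodic orbits are hyperbolic and repelling. By Mañé's theorem the points which never enter $C_n$ then form a hyperbolic set of measure zero [12, Ch. III]. □

**Theorem 3.2** (Topological classes). *Let $f$ and $g$ be of the same bounded combinatorial type, each defined on the closure of its interval $C_0$. If all their periodic orbits are hyperbolic and repelling, then $f$ and $g$ are topologically conjugate.*

*Proof.* The type determines the itineraries of the critical orbits. An interval on which all iterates are continuous is either wandering or converges to a periodic orbit, and both are excluded. So the preimages of $0$ are dense for both maps. The order-preserving correspondence between these preimages [7, Section 2] extends to a conjugacy. □

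## 4. Outline of the proof

The main case is when the left half of $C_n$ is never much shorter than the right half. Let $J$ be a wandering interval. Write its successive closest approaches to $0$ from the left as
$$(-e^{-Y_j},\,-e^{-Y_j-\beta_j}).$$
Thus $Y_j$ is the depth and $\beta_j$ is the width, on a logarithmic scale. We show that $\beta_j$ becomes large, and that from then on
$$\beta_{j+1}\ge\rho\beta_j-K,\qquad Y_{j+1}\le\rho Y_j-\theta\rho\beta_j+K, \tag{4.1}$$
with $\theta>0$. These inequalities force $Y_j/\rho^j\to-\infty$, which is absurd.

The first inequality needs control of distortion on one side only (Section 6). The second, without the term $\theta\rho\beta_j$, comes from a Denjoy-type lower bound for the derivative of the return maps. That weaker form is exactly compatible with a wandering interval, so the extra term is the heart of the proof (Section 7). A wide interval next to $0$ forces the right half of $C_n$ to shrink abruptly. With bounded return times this needs a large derivative somewhere, and every source of such a derivative improves the Denjoy bound.

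Closest approaches are used as in Guckenheimer [4], and cutting times as in Hofbauer [5]. Extending a branch beyond its critical value in Section 6 is close in spirit to the semi-extensions of [6].

## 5. Towers and distortion

### 5.1. Normalization

The orbit of a wandering interval accumulates on $0$. Otherwise we could change $f$ near $0$ into a $\mathcal C^2$ map with non-flat critical points, and such maps have no wandering intervals [8], [12, Ch. IV]. It is therefore enough to prove the theorem for $f_0$. We assume from now on that $I=\overline{C_0}$ and $|I|\le1$.

The letters $K$ and $\varepsilon$ denote large and small positive constants which depend only on $f$ and $N$. They may change from line to line. We write $g[x,y]=(g(y)-g(x))/(y-x)$.

Write $C_n=(-l_n,r_n)$, $A_n=f^{\tau_n}$, $c_k=f^k(0^-)$ and $a_n=A_n(0^-)$. The floors $f^i(C_n^-)$, $0<i<\tau_n$, form one *tower*, and the floors of $C_n^+$ form another. Points of a floor have a common entry time to $C_n$. So the floors of one tower are disjoint, and each floor meets at most one floor of the other tower.

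The least period of $-l_n$ is $\tau_n\to\infty$, and the period of $r_n$ also tends to infinity. Since $c_k\notin C_n$ for $k<\tau_n$, the orbit of $f(0^-)$ never hits $0$. The same holds for $f(0^+)$.

If $a_n\le0$, then $A_n$ would preserve $C_n^-$ and hence fix the periodic point $-l_{n+1}$. This is impossible, so
$$A_n(C_{n+1}^-)\subset C_n^+\setminus C_{n+1}.$$
The interval between two fixed points of $A_n$ is invariant, so it cannot contain $B_n(0^+)$. The symmetric statements hold for $B_n$. We may therefore shrink $C_n$ to the fixed points of $A_n$ and $B_n$ nearest to $0$, and assume that
$$A_n(x)>x\ \text{ on }(-l_n,0],\qquad B_n(x)<x\ \text{ on }[0,r_n). \tag{5.1}$$

The endpoints of $C_n$ never enter $C_n$. Hence, if $f^t(x)$ is the first entry of $x$ to $C_n$, then $f^t$ maps an interval around $x$ diffeomorphically *onto* $C_n$, and the earlier images of this interval avoid $C_n$. Indeed, an earlier image which met $C_n$ would contain one of its endpoints.

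### 5.2. Distortion

For an interval $H=(x,y)$ not containing $0$, put
$$\operatorname{wd}(H)=\bigl|\log(y/x)\bigr|,\qquad \operatorname{wd}_1(H)=\min\{\operatorname{wd}(H),1\}.$$

**Lemma 5.1.** *Put $\eta=K|f(H)|$. Then $\log Df$ varies by at most $\eta+(\rho-1)\operatorname{wd}(H)$ on $H$. If $H$ lies to the right of $0$, then*
$$Df(x)\le e^{\eta}f[x,y],\qquad Df(y)\ge e^{-\eta}f[x,y].$$
*If $H$ lies to the left of $0$, then*
$$Df(x)\le e^{\eta+K\operatorname{wd}_1(H)}f[x,y],\qquad Df(y)\ge e^{-\eta-(\rho-1)\operatorname{wd}(H)+\varepsilon\operatorname{wd}_1(H)}f[x,y].$$

*Proof.* Since $\log D\varphi_\pm$ is Lipschitz, the maps $\varphi_\pm$ account for the factors $e^{\pm\eta}$. On the right the power map is convex. On the left its slope over $H$ equals its derivative at $x$ times the mean of $s^{\rho-1}$ over $(e^{-\operatorname{wd}(H)},1)$. This mean lies between $e^{-K\operatorname{wd}_1(H)}$ and $e^{-\varepsilon\operatorname{wd}_1(H)}$. □

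For $e<x<y<w$ let
$$\chi=\frac{(x-e)(w-y)}{(y-x)(w-e)}.$$

**Lemma 5.2.** *Let $g=f^t$ be continuous on $(e,w)$. Then $g$ multiplies $\chi$ by at most $\kappa=\exp(K\Sigma)$, where $\Sigma$ is either of the sums*
$$\sum_{i=1}^t|f^i(x,w)|,\qquad\sum_{i=1}^t|f^i(e,y)|.$$
*If $\chi\le\varepsilon$ and $\sum_{i=1}^t|f^i(x,y)|\le1$, then this last sum may also be taken for $\Sigma$. In each case*
$$g[y,w]\le\kappa\,\frac{g(w)-g(e)}{g(x)-g(e)}\,g[x,y], \tag{5.2}$$
$$g[e,x]\le\kappa\,\frac{g(w)-g(e)}{g(w)-g(y)}\,g[x,y]. \tag{5.3}$$

*Proof.* The power map has negative Schwarzian derivative, so it does not increase $\chi$. A diffeomorphism $\varphi$ with $|D\log D\varphi|\le L$ multiplies $\chi$ by
$$\frac{\varphi[y,w]}{\varphi[x,y]}\cdot\frac{\varphi[e,x]}{\varphi[e,w]}.$$
The first factor is at most $e^{L(w-x)}$. So is the second: $\varphi[e,w]$ is an average of $\varphi[e,x]$ and $\varphi[x,w]\ge e^{-L(w-e)}\varphi[e,x]$, the latter with weight $(w-x)/(w-e)$, and the arithmetic mean dominates the geometric mean. By symmetry the product is also at most $e^{2L(y-e)}$. This gives the first two choices of $\Sigma$.

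As long as $\chi\le1/3$, one of the two outer intervals is no longer than the middle one. The third choice follows by induction. Inequalities (5.2) and (5.3) follow by rearranging. □

### 5.3. A lower bound for the return map

Let $S_n$ be the sum of $\operatorname{wd}_1$ over all floors of level $n$, from both towers, which lie to the left of $0$.

**Lemma 5.3.** *There is $\alpha>0$ such that for all $n$ and all $u\in C_n^-$,*
$$DA_n(u)\ge\varepsilon e^{\alpha S_n}|u|^{\rho-1}.$$

*Proof.* Write $A_n=\Phi\circ f$ and $H=(-l_n,u)$. By (5.1) we have $|A_n(H)|\ge|H|$. So the slope of $\Phi$ over $f(H)$ is at least $\varepsilon l_n^{1-\rho}$.

Let $H_1,H_2,\dots$ be those intervals $f^i(H)$, $0<i<\tau_n$, which lie to the left of $0$. They are disjoint subintervals of $[-1,-l_n]$. Hence
$$U=\log(1/l_n)-\sum\operatorname{wd}(H_j)$$
is the $dx/|x|$-measure of the part of $[-1,-l_n]$ that they leave uncovered. Lemma 5.1 gives
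$$D\Phi(f(u))\ge\varepsilon\exp\Bigl((\rho-1)U+\varepsilon\sum\operatorname{wd}_1(H_j)\Bigr).$$
Each floor meets at most one $H_j$, and each $H_j$ meets at most one floor of each tower. Therefore $S_n\le2U+2\sum\operatorname{wd}_1(H_j)$, and the lemma follows. □

### 5.4. First consequences

**Lemma 5.4.**

1. *$|C_n|\to0$.*
2. *No iterate of $f$ maps an interval with endpoint $0$ continuously into itself.*
3. *If all iterates are continuous on an interval $H$ whose orbit accumulates on $0$, then $H$ is wandering.*

*Proof.* (1) Suppose $l_n\ge l>0$ for all $n$. The intervals $A_n((-l,0))\subset C_n\setminus C_{n+1}$ are disjoint, and by Lemma 5.3 each has length at least $\varepsilon l^\rho$. This is impossible. The right side is symmetric.

(2) By (1), such an interval contains periodic points of arbitrarily large period. But an increasing map fixes all its periodic points.

(3) Suppose $f^s(H)$ meets $f^{s+k}(H)$. Then $\bigcup_jf^{s+jk}(H)$ is an interval which $f^k$ maps into itself. One of its first $k$ images has endpoint $0$, contrary to (2). The orbit of $H$ cannot converge to a periodic orbit, since the critical orbits avoid $0$. □

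## 6. One-sided distortion

Fix a level $n$ with $l=l_n\ge r_n/4$. Consider points $x<y<w$ such that $f^t$ is continuous on $(x,w)$ and maps it into $C_n$. Assume that each earlier image either lies in $C_n$ or is disjoint from it. Denote the images of the three points by $x_i,y_i,w_i$, and put
$$\sigma_i=\frac{w_i-y_i}{y_i-x_i},\qquad\mathcal V=\{i<t:(x_i,w_i)\subset C_n^+\}.$$
For $i\in\mathcal V$ put $\delta_i=(w_i-x_i)/w_i$. The next lemma says that the ratio $\sigma$ can grow appreciably only at the times in $\mathcal V$.

**Lemma 6.1.**

**(A)** *Suppose $(x,w)$ lies in $C_n$ or in a floor, returns to $C_n$ at most $N^2$ times up to time $t$, and $x_t\ge-l/2$. If either $\sigma_0\le\varepsilon$, or $w_i\le Ky_i$ for all $i\in\mathcal V$, then $\sigma_t\le K\sigma_0$.*

**(B)** *Suppose the intervals $(x_i,y_i)$ are pairwise disjoint and $\sigma_i\le\varepsilon$ for $i\in\mathcal V\cup\{0\}$. Then*
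$$\sigma_t\le K\sigma_0\,\frac{w_t+l}{x_t+l}\,\exp\Bigl(K\sum_{i\in\mathcal V}\delta_i\Bigr).$$

*Proof.* Split the orbit into the single steps $i\to i+1$ with $i\in\mathcal V$, and the blocks between these steps.

A block from time $i$ to time $j$ consists of a first entry to $C_n$, possibly trivial, followed by iterates of $A_n$. The first-entry map extends onto $C_n$, and $A_n$ fixes $-l$. So the block extends continuously to the left until its image reaches $-l$. By (5.2),
$$\sigma_j\le\kappa\,\sigma_i\,\frac{w_j+l}{x_j+l}.$$
If $j\in\mathcal V$, the last fraction is at most $1+4\delta_j$.

For a step with $i\in\mathcal V$ we have
$$\sigma_{i+1}\le(w_i/y_i)^{\rho-1}e^{K\delta_i}\sigma_i.$$
To see this, note that the ratio of the two slopes of the power map is at most $(w_i/x_i)^{\rho-1}$, and also at most $\rho(w_i/y_i)^{\rho-1}$. Use the first bound if $\delta_i\le1/2$ and the second otherwise. If $\sigma_i\le1$, then $w_i\le2y_i$ and the whole factor is at most $e^{K\delta_i}$.

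In case (A) the lengths $w_i-x_i$ have bounded sum, so the product of the constants $\kappa$ is bounded. The set $\mathcal V$ has boundedly many elements. If $\sigma_0\le\varepsilon$, induction gives $\sigma_i\le1$ for $i\in\mathcal V$. This proves (A).

In case (B) each block starts with $\chi\le\sigma\le K\varepsilon$. We may therefore use the third choice of $\Sigma$ in Lemma 5.2. By disjointness the product of the constants $\kappa$ is again bounded, and (B) follows. □

## 7. The critical orbit

Let $x<0$ be a point whose orbit avoids $0$. Denote by $k(x)$ the first time $k$ such that $f^k(x)<0<c_k$. The map $f^{k(x)}$ is continuous on $(x,0)$. Since $f^{\tau_n}(-l_n)=-l_n$ and $a_n>0$,
$$x\le-l_n\quad\Longrightarrow\quad k(x)\le\tau_n. \tag{7.1}$$

This section proves the following estimate.

**Proposition 7.1.** *There is $\theta\in(0,1)$ with the following property. Suppose that $l_m\ge r_m/4$ and $x\in C_{m+1}^-\setminus C_{m+2}$. Put $k=k(x)$ and $L=c_k-f^k(x)$. Then*
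$$L\ge\varepsilon|x|^\rho\,(L/c_k)^\theta.$$

For the rest of the section we drop the index $m$ from $l,r,a,A,B,S$. Put
$$E=\frac r{r-a},\qquad\gamma=\frac{\rho-1}\rho,\qquad\Gamma=\min\{Ee^{\alpha S},\,r^{-\gamma}\}\ge1.$$

### 7.1. The decay of the right half

**Lemma 7.2.** *There is $\theta'>0$ such that $\Gamma\ge\varepsilon\,(r/r_{m+3})^{\theta'}$.*

*Proof.* The point $q=r_{m+3}$ has period at most $N^3$ under $f_m$, and its multiplier is at least $1$ by (5.1). Its orbit lies to the left of $a$, because the rightmost point of the orbit cannot be an image under $B$.

The multiplier is the product along the orbit of
$$\Delta(u)=Df_m(u)\,\frac{r-u}{r-f_m(u)}.$$
For $u>0$, apply Lemma 5.1 to the successive images of $(u,r)$. This gives
$$\Delta(u)\le Ke^{KS}(u/r)^{\rho-1}.$$
For $u<0$, the same lemma applied to the images of $(u,0)$ gives
$$DA(u)\le Ke^{KS}\,\frac{a-A(u)}{|u|}.$$
Hence $\Delta(u)\le Ke^{KS}$ when $u\le-r/8$.

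If $-r/8<u<0$, use (5.2) for $A$ with $e=-l$, $x=-3r/16$, $y=u$ and $w\downarrow u$. By (5.1) we have $A(x)+l\ge l/4$ and $A[x,u]\le19$. So $DA(u)\le K$, and therefore $\Delta(u)\le KE$.

Multiplying along the orbit gives
$$1\le(KEe^{KS})^{N^3}(q/r)^{\rho-1}.$$
This is the required bound for $Ee^{\alpha S}$.

Next write either branch of $f_m$ as $\Phi\circ f$. The mean slope of $\Phi$ is at most $Kr^{-\rho}$. By Lemma 5.1 its distortion is at most $K(lr)^{1-\rho}$. So $Df_m(u)\le Kr^{-K}|u|^{\rho-1}$ on $C_m$, and
$$1\le(Kr^{-K})^{N^3}q^{\rho-1}.$$
This is the required bound for $r^{-\gamma}$. □

### 7.2. Cutting times

Call $k$ a *cutting time* if $0$ lies in the image under $f^k$ of the maximal interval $(-p,0)$ on which $f^k$ is continuous. Let
$$\tau_m=k_0<k_1<\dots<k_M=\tau_{m+2}$$
be the cutting times in this range. Put $F_i=f^{k_i}$ and $z_i=c_{k_i}>0$, so that $F_0=A$ and $z_0=a$.

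For $i\ge1$ the maximal interval for $F_i$ is $V_i=(-p_i,0)\subset C_m^-$, where $F_{i-1}(-p_i)=0$. Write $F_i(V_i)=(-d_i,z_i)$. Each $k_i$ is a return time of $0^-$ to $C_m$. So $M\le N^2$, and $F_i$ consists of at most $N^2$ returns.

Let $\mu_i=\min\{z_0,\dots,z_{i-1}\}$. Then
$$c_k>0,\ k<k_i\quad\Longrightarrow\quad c_k\ge\mu_i. \tag{7.2}$$
For $k<k_0$ this holds because $c_k\notin C_m$. For $k_j<k<k_{j+1}$, the map $f^{k-k_j}$ sends $(0,z_j)$ continuously to an interval of positive numbers ending at $c_k$. So $c_k>z_j$ by Lemma 5.4(2).

Call $i\ge1$ *deep* if $z_i\le\mu_i/2$. Let $j(i)$ be the last deep index before $i$, or $0$ if there is none. Then
$$\mu_i\ge2^{-M}z_{j(i)}. \tag{7.3}$$

**Lemma 7.3.** *If $i$ is deep, then $d_i\ge\varepsilon p_i$.*

*Proof.* We may assume $d_i<p_i$. Define $g$ on $U=(-d_i,z_{i-1})$ to be $F_{i-1}$ on the left of $0$ and $f^{k_i-k_{i-1}}$ on the right. The left branch maps into $(0,z_{i-1})$ and the right branch maps onto $(-d_i,z_i)$. So $g$ maps $U$ into itself.

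Suppose $F_{i-1}(-d_i)>z_i$. Then $g$ is injective and preserves cyclic order, so it has a rotation number and all its periodic orbits have the same period. This is impossible, since $U$ contains $f$-periodic points of arbitrarily large period. Hence
$$F_{i-1}(-d_i)\le z_i\le z_{i-1}/2.$$

Thus $F_{i-1}$ sends the triple $(-p_i,-d_i,0)$ to a triple with left point $0$ and ratio $\sigma\ge1$. Apply Lemma 6.1(A) to the image of $(-p_i,-d_i,0)$ under $f$. It shows that the ratio of this image is at least $\varepsilon$. Hence $d_i\ge\varepsilon p_i$. □

**Lemma 7.4.** *If $i$ is deep, then $z_i-F_i(u)\ge\varepsilon\Gamma|u|^\rho$ for all $u\in V_i$.*

*Proof.* Lemma 5.3 gives
$$a-A(u)\ge\varepsilon e^{\alpha S}|u|^\rho\qquad(u\in C_m^-). \tag{7.4}$$
In particular $p_1^\rho\le Kr$, and so
$$|u|\ge\varepsilon r^{-\gamma}|u|^\rho\qquad(|u|\le p_1). \tag{7.5}$$
We argue by induction on $i$. The constants deteriorate at most $M$ times.

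*A general bound.* Write $F_i=\Phi\circ f$. Extend $\Phi$ continuously as far as possible to the right of $c_1$, and let $v>z_i$ be the right end of the image. Either $v=r_0$, or $v=c_k$ for some $k<k_i$. By (7.2), $v\ge\mu_i\ge2z_i$.

Put $h=\min\{d_i,v\}$ and let $u^*\in[-p_i,0)$ satisfy $F_i(u^*)=-h$. For $u^*<u<0$, apply (5.3) to $\Phi$ with the four points $f(u^*)$, $f(u)$, $c_1$ and $\Phi^{-1}(v)$. The fraction in (5.3) is at most $4$. The constant $\kappa$ is bounded, by the second choice of $\Sigma$. Therefore
$$\Phi[f(u),c_1]\ge\varepsilon\,\Phi[f(u^*),c_1]\ge\varepsilon h/p_i^\rho.$$
It follows that
$$z_i-F_i(u)\ge\varepsilon h\,(|u|/p_i)^\rho.$$
This is also true, trivially, for $-p_i<u\le u^*$.

Let $j=j(i)$. Lemma 7.3, (7.3) and (7.5) give
$$h/p_i^\rho\ge\varepsilon\min\{r^{-\gamma},\,z_j/p_i^\rho\}.$$
Moreover $z_j\ge z_j-F_j(-p_i)$, because $F_j(-p_i)\ge0$. If $j\ge1$, the lemma now follows from the induction hypothesis. If $j=0$ and $a\le r/2$, then $E\le2$ and it follows from (7.4).

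*The case $j=0$ and $a>r/2$.* If $F_i(u)<-l/2$, then $z_i-F_i(u)\ge|u|/2$ and (7.5) suffices. So assume $F_i(u)\ge-l/2$.

Put $G=f^{k_i-k_0}$, and let $a'\in(a,r]$ be maximal such that $G$ is continuous on $(a,a')$. The left limit of $G$ at $a'$ is either $r$ or a point $c_k$ with $k<k_i$. So it is at least $\mu_i$, and it exceeds $z_i$ by at least $\mu_i/2\ge\varepsilon r$.

Apply Lemma 6.1(A) to $G$ and the triple $(A(u),a,a')$. At each visit to $C_m^+$ the middle point is at least $\mu_i\ge\varepsilon r$, so the hypothesis holds. We obtain
$$\frac{\varepsilon r}{z_i-F_i(u)}\le K\,\frac{r-a}{a-A(u)}.$$
Together with (7.4), this gives $z_i-F_i(u)\ge\varepsilon Ee^{\alpha S}|u|^\rho$. □

### 7.3. Proof of Proposition 7.1

Since $x\in C_{m+1}^-$, we have $A(x)>0$. By (7.1), $k(x)=k_i$ for some $1\le i\le M$. Thus $c_k=z_i$ and $x\in V_i$.

Suppose $i$ is not deep, and let $j=j(i)$. Since $F_j(x)>0$, inequality (7.3) together with Lemma 7.4 or (7.4) gives
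$$z_i\ge\varepsilon z_j\ge\varepsilon\bigl(z_j-F_j(x)\bigr)\ge\varepsilon|x|^\rho.$$
So $L\ge\varepsilon|x|^\rho(L/z_i)$, which is more than is claimed.

Suppose $i$ is deep. We have $z_i\ge r_{m+3}$ because $k_i<\tau_{m+3}$. Also $r\ge\varepsilon|x|^\rho$ by (7.4). Lemmas 7.4 and 7.2 give
$$\frac L{|x|^\rho}\ge\varepsilon\Bigl(\frac r{z_i}\Bigr)^{\theta'}\ge\varepsilon\Bigl(\frac{|x|^\rho}L\Bigr)^{\theta'}\Bigl(\frac L{z_i}\Bigr)^{\theta'}.$$
This is the claim with $\theta=\theta'/(1+\theta')$. □

## 8. Proof of the main theorem

Suppose that $J$ is a wandering interval. By Lemma 5.4(3) we may enlarge $J$ to a maximal interval on which all iterates are continuous. Write $J_t=f^t(J)=(x_t,y_t)$. These intervals contain no periodic points, so $0$ is not an endpoint of any of them. By (5.1) they visit both halves of every $C_n$.

Let $T_t\supset J$ be the maximal interval on which $f^t$ is continuous, and let $w_t$ be the right end of $f^t(T_t)$. Call $t$ a *cut* if $y_t<0<w_t$. If $s$ is a cut, the next cut is $s+k(x)$ for any $x\in J_s$, and $w_{s+k}=c_k$ for $1\le k\le k(x)$.

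Let $I_n\supset J$ be the interval which is mapped onto $C_n$ at the first entry of $J$. The entry times tend to infinity and $J$ is maximal, so
$$\xi_n:=|I_n\setminus J|/|J|\to0.$$

Once a level $n$ is fixed, we put, at each visit $J_t\subset C_n$,
$$\hat w_t=\min\{w_t,r_n\},\qquad\sigma_t=\frac{\hat w_t-y_t}{y_t-x_t}.$$
We have $\hat w_t=r_n$ up to and including the first visit to $C_n^-$, which is a cut. After that $\hat w_t=w_t$, and all further cuts take place in $C_n$.

### 8.1. The right part stays short

**Lemma 8.1.** *Let $n<n'$ satisfy $l_n\ge r_n/4$ and $r_{n'-1}\ge r_n/2$. Suppose that $J_t\subset C_n$ and that $J$ does not visit $C_{n'}^-$ before time $t$. Let $\xi$ be either $\xi_n$, or $|y_s/x_s|^\rho$ for some cut $s<t$ with $J_s\subset C_n$. If $\xi\le\varepsilon$, then*
$$\sigma_t\le K\xi\,\frac{\hat w_t+l_n}{x_t+l_n}.$$

*Proof.* We use induction on $t$. Pull back the triple $(x_t,y_t,\hat w_t)$ along the orbit of $J$, to time $0$ in the first case and to time $s+1$ in the second. Its ratio at that time is at most $K\xi$.

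At each intermediate visit $J_i\subset C_n^+$, the right point of the pulled-back triple is at most $\hat w_i$. The induction hypothesis gives $\sigma_i\le5K\xi$, which is small. By Lemma 6.1(B) it remains to bound the sum over these visits of
$$\delta_i=(\hat w_i-x_i)/\hat w_i$$
by a constant depending only on $N$. We only use that $\sigma_i\le1$.

If $\hat w_i\ge r_n/2$, then $\delta_i\le4|J_i|/r_n$. By disjointness these terms sum to at most $4$.

Otherwise $\hat w_i=c_k\in C_{n'-1}$, where $i-k$ is the last cut before $i$. The interval $J_{i-k}$ lies to the left of $C_{n'}$, so $k\le\tau_{n'}$ by (7.1). This leaves at most $N$ possible values of $c_k$.

Fix one such value $c$. The corresponding intervals $J_i$ are disjoint and satisfy $c-y_i\le(c-x_i)/2$. Ordered from left to right, their distances $c-x_i$ therefore decrease at least by half at each step. Their terms $\delta_i$ sum to at most $2$. The total is at most $2N+4$. □

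### 8.2. The longer half cannot keep changing sides

Suppose that each of the inequalities $l_n\ge4r_n$ and $r_n\ge4l_n$ holds for infinitely many $n$. Choose a large level $n$ of the first kind such that the next level of either kind is of the second kind. At that next level the left half has length at most $l_n/16$.

Let $n'>n$ be the first level with $l_{n'}\le l_n/2$. No level in $(n,n']$ is of the first kind. Hence $r_{n'}\ge l_{n'}/4$. Also $r_{n'-1}\ge r_n/2$: either $n'-1=n$, or $r_{n'-1}\ge l_{n'-1}/4\ge l_n/8$.

Let $t$ be the time of the first visit of $J$ to $C_{n'}^-$. We claim that $\hat w_t\ge r_{n'}$. If $\hat w_t\ne r_n$, then $\hat w_t=c_k$, where $t-k$ is a cut to the left of $C_{n'}$ and $k\le\tau_{n'}$. Equality $k=\tau_{n'}$ would put $J_t$ to the left of $-l_{n'}$. So $k<\tau_{n'}$ and $c_k\notin C_{n'}$, which proves the claim.

It follows that $\sigma_t\ge1/4$. But $x_t\ge-l_n/2$, so Lemma 8.1 gives $\sigma_t\le K\xi_n$. This is a contradiction for large $n$.

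After conjugating by $x\mapsto-x$ if necessary, we may therefore assume that
$$l_n\ge r_n/4\quad\text{for all large }n.$$

### 8.3. Closest approaches

Call $t$ a *closest approach* if $J_t$ lies to the left of $0$ and is closer to $0$ than all earlier images on that side. There are infinitely many closest approaches.

All but finitely many of them are cuts. Indeed, let $s'$ be the last cut before a closest approach $t$. If $w_t\le0$, then $f^{t-s'}$ maps $(x_{s'},0)$ continuously into itself, contrary to Lemma 5.4(2).

At a closest approach $t$ put
$$Y_t=\log(1/|x_t|)\ge0,\qquad\beta_t=\log(x_t/y_t).$$
Let $s<t$ be consecutive closest approaches, with $s$ large. Define $n$ by $J_s\subset C_n\setminus C_{n+1}$. Then Lemma 8.1 applies with $n'=n+1$, and $\hat w_t=w_t$. Since $t$ is a cut,
$$|y_t|+w_t\le\sigma_t|x_t|. \tag{8.1}$$

**The widths are unbounded.** Since $|J_t|\to0$, there are infinitely many such pairs with $|J_t|\le|J_s|$. For these, $x_t+l_n\ge|J_s|\ge|J_t|$. Lemma 8.1 gives
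$$\sigma_t\le K\xi_n(2+\sigma_t).$$
So $\sigma_t\to0$ along these pairs, and $\beta_t\to\infty$ by (8.1).

**The widths grow.** Suppose that $\beta_s$ is large. Then $|x_t|\le|y_s|\le l_n/2$. Lemma 8.1 with $\xi=e^{-\rho\beta_s}$ gives $\sigma_t\le Ke^{-\rho\beta_s}$. By (8.1),
$$\beta_t\ge\rho\beta_s-K.$$

**The depths grow more slowly.** Keep $\beta_s$ large, and let $s'\in[s,t)$ be the last cut before $t$. Then $J_{s'}\subset C_n^-\setminus C_{n+1}$ and $|x_{s'}|\ge|x_s|$. Apply Proposition 7.1 with $m=n-1$ to points of $J_{s'}$ tending to $x_{s'}$. In the limit $c_k=w_t$ and $L=w_t+|x_t|$. By (8.1) we have $L\le2|x_t|$ and $L/w_t\ge1/\sigma_t$. Therefore
$$|x_t|\ge\varepsilon|x_s|^\rho\sigma_t^{-\theta},$$
and so
$$Y_t\le\rho Y_s-\theta\rho\beta_s+K.$$

We have proved (4.1). Number the closest approaches $j=0,1,2,\dots$, starting from a late one at which the width is very large. The first inequality in (4.1) then applies at every step and gives $\beta_j\ge\rho^j$. The second gives
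$$\frac{Y_{j+1}}{\rho^{j+1}}\le\frac{Y_j}{\rho^j}-\theta+\frac K{\rho^{j+1}}.$$
Hence $Y_j<0$ for large $j$, which is impossible. This proves Theorem 2.5. □
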